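\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}

\title{The Minkowski dimension of sticky Kakeya sets via renormalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that sticky Kakeya sets have full Minkowski and packing dimension in every Euclidean space. This settles the Minkowski form of the sticky Kakeya conjecture of Wang and Zahl, which was known in dimensions at most four. We also obtain full Hausdorff dimension when stickiness holds with a mild rate. The proof combines a non-conformal renormalization in the space of lines with elementary entropy inequalities and a linearity test.
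\end{abstract}

\section{Introduction}

Let $n\geq1$ and let $K\subseteq\R^{n+1}$ be a Kakeya set, that is, a compact set containing a unit segment in every direction. The lines carrying these segments form a set of dimension at least $n$ in the manifold of lines. One says that $K$ is \emph{sticky} if the segments can be chosen so that this set of lines has packing dimension exactly $n$. This paper concerns the following conjecture, stated by Wang and Zahl \cite{WZ1}.

\begin{conjecture}\label{conj}
A sticky Kakeya set in $\R^{n+1}$ has Minkowski and Hausdorff dimension $n+1$.
\end{conjecture}

Stickiness was introduced by Katz, \L aba and Tao \cite{KLT} in their work on the Minkowski dimension of Kakeya sets, and the sticky case has become a central case of the Kakeya conjecture. Wang and Zahl proved Conjecture \ref{conj} in $\R^3$ \cite{WZ1}, and this was the first step in their solution of the Kakeya conjecture there \cite{WZ2}.

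The conjecture also holds in $\R^2$, by the theorem of Davies \cite{Davies}, and in $\R^4$ it follows from a recent preprint on general Kakeya sets \cite{OAI}. The earlier bound for sticky sets in $\R^4$ was $13/4$ \cite{RC}. We know of no result giving full dimension in $\R^d$ for any $d\geq5$. For large $d$ the bounds for general Kakeya sets are about $0.6d$; see \cite{KT,HRZ}.

Our main result holds in all dimensions.

\begin{thm}\label{thm:mink}
Every sticky Kakeya set in $\R^{n+1}$ has lower Minkowski dimension $n+1$ and packing dimension $n+1$.
\end{thm}

We do not settle the Hausdorff form of the conjecture in full, but we prove it when stickiness comes with a rate. Identify the affine map $t\mapsto x+tv$, and the line which is its graph, with the point $z=(v,x)\in\R^n\times\R^n$. Write
\[
pz=v,\qquad \pi_tz=x+tv
\]
for the direction of the line and its position at height $t$.

\begin{thm}\label{thm:haus}
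Let $E\subseteq\R^{2n}$ be a compact set such that $pE$ has positive Lebesgue measure. Suppose that for some $0<\gamma<1$ and all small $\delta$, it can be covered by $\delta^{-n}\exp((\log\frac1\delta)^\gamma)$ balls of radius $\delta$. Then $\{(t,\pi_tz):0\leq t\leq1,\ z\in E\}$ has Hausdorff dimension $n+1$.
\end{thm}

Both theorems come from an entropy estimate. Let $H$ denote Shannon entropy in base $2$. For a vector $w$ let $[w]_b=\lfloor2^bw\rfloor$, taken coordinatewise, so that $[w]_b$ labels the level-$b$ dyadic cube containing $w$.

\begin{thm}\label{thm:main}
For every $n$ and $\varepsilon>0$ there is $\eta>0$ such that the following holds for all integers $h>1/\eta$. Let $z=(v,x)$ be a random point of $[0,1)^{2n}$ with
\begin{equation}\label{eq:hyp}
H([v]_h\mid[z]_b)\geq n(h-b)-\eta h\qquad\text{for all }0\leq b\leq h.
\end{equation}
Then $\int_0^1H([\pi_tz]_h)\,dt\geq(n-\varepsilon)h$.
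\end{thm}

The plan of the proof is taken from the work of Algom, Hochman and Wu \cite{AHW} on embeddings of self-similar sets. They treat a set of affine maps as a fractal on which evaluation acts as a projection. They magnify it non-conformally, and use this to amplify a quantity that had been chosen maximal. We do the same with the maps $t\mapsto x+tv$. In an extremal counterexample, we choose a subspace $S$, as large as possible, along which the slice at height $t$ has full entropy. We then choose a subspace $L\leq\R^{2n}$, as small as possible, whose translates contain the fibres of $z\mapsto\pi_tz\bmod S$. After renormalization, a small change of $t$ acts on the slice as a translation which does not increase entropy. Maximality of $S$ then forces $S$ to be differentiable in $t$, and minimality of $L$ forces the derivative of $L$ to vanish. The bound $\dim\pi_tL\leq\dim S$ therefore extends to $t=\infty$, where it says that the directions carry no more entropy than the slices.

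Several other ideas are borrowed. The subspaces $S$ are a version of the grains of \cite{KLT,WZ1} and of Hochman's saturated subspaces \cite{Hochman}. Extremal counterexamples, and the aim of showing that grains vary regularly with $t$, come from \cite{WZ1}. Approximate product structure inside thin tubes was used by Orponen \cite{Orponen}, and the comparison of two projections at distance $r$ between the scales $r$ and $r^2$ by Wu \cite{Wu}. Lemma \ref{lem:linear-entropy} and Section \ref{sec:haus} use local entropy averages \cite{HS}, and the passage to $t=\infty$ recalls Dvir's argument \cite{Dvir}.

The main new point is that $t$ stays exactly uniformly distributed throughout. This lets us replace the sum-product input of \cite{WZ1} by the fact that bounded additive functions on an interval are linear, much as in Edgar and Miller's work on subrings \cite{EM}. It is also the reason for the rate in Theorem \ref{thm:haus}: Hausdorff dimension requires one to handle small sets of heights.

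Section \ref{sec:prelim} contains three elementary lemmas. Section \ref{sec:extremal} constructs the extremal configuration, and Section \ref{sec:renorm} carries out the renormalization. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Theorems \ref{thm:mink} and \ref{thm:haus} in Section \ref{sec:rest}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Logarithms are in base $2$, and implicit constants may depend on $n$. For a subspace $U$ of a Euclidean space, $P_U$ is the orthogonal projection onto $U$, and $Q_U=\mathrm{Id}-P_U$. For a vector $e$, possibly zero, $Q_e=Q_{\R e}$.

We write $I(\cdot\,;\cdot)$ for mutual information, and use the chain rule and the data processing inequality freely. If $W_1,\ldots,W_j$ are conditionally independent given $X$, then
\begin{equation}\label{eq:subadd}
I(W_1,\ldots,W_j;X)\leq\sum_i I(W_i;X).
\end{equation}
For independent, finitely valued $W_1,W_2,W_3\in\Z^n$ we have the Kaimanovich--Vershik inequality \cite{KV},
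\begin{equation}\label{eq:KV}
H(W_1+W_2+W_3)+H(W_3)\leq H(W_1+W_3)+H(W_2+W_3).
\end{equation}

\subsection{Translations that do not increase entropy}

All random variables in this subsection take finitely many values. The first lemma says that translations which do not increase entropy can be added. Its pigeonholing follows the asymmetric Balog--Szemer\'edi--Gowers theorem \cite{TV}.

\begin{lem}\label{lem:sums}
Let $u\in\Z^n$ and $X$ be random variables, and let $f_1,f_2,f_3$ be $\Z^n$-valued functions. Suppose that $I(u;X)\leq\beta$ and $I(u+f_i(X);X)\leq\beta$ for $i=1,2,3$. Let $f=f_1+f_2-f_3$. Then for every integer $q\geq1$ there is a random variable $W$, with the same law as $u$, such that $I(W;X)\leq\beta$ and
\[
H(W-f(X))\leq H(W)+O\big(H(u)/q+2^q\beta\big).
\]
\end{lem}

\begin{proof}
Define a \emph{step of type $i$} from $u$ to $u'$ as follows. Draw $X$ given $u$, and let $(u',X')$ be a conditionally independent copy of $(u,X)$ given $u+f_i(X)$. The pair $(u,u')$ is exchangeable, $u'-u=f_i(X)-f_i(X')$, and $I(X';u,X)\leq\beta$. Hence
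\[
I(u;u'-u)\leq I(u;X,X')\leq2\beta.
\]

Let $u=u_0,u_1,\ldots$ be the Markov chain whose steps have independent uniformly chosen types. It is stationary and reversible, so $\phi(j)=H(u_j\mid u_0)$ is non-decreasing and at most $H(u)$. The chain rule and the Markov property give $I(u_0;u_j-u_0)\leq\sum_{l=1}^jI(u_{l-1};u_l-u_{l-1})\leq2j\beta$. Thus
\begin{equation}\label{eq:increment}
H(u_j-u_0)\leq H(u_j\mid u_0)+2j\beta,
\end{equation}
and this remains true if the type of the first step is prescribed.

Choose $j\in\{1,2,4,\ldots,2^{q-1}\}$ with $\phi(2j)-\phi(j)\leq H(u)/q$, and put $\kappa=3H(u)/q+8j\beta$. Let $W_1,W_2,W_3$ be the endpoints of three runs of length $j$ from $u$ which, given $u$, are independent of each other and of $X$. By reversibility, $W_1$ and $W_2$ are the ends of a run of length $2j$. So \eqref{eq:increment} gives $H(W_1-W_2\mid u)\leq\phi(j)+\kappa$, and by \eqref{eq:KV},
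\begin{equation}\label{eq:triple}
H(W_1+W_2-W_3\mid u)\leq\phi(j)+2\kappa.
\end{equation}

Next, take a step of type $i$ from $(u,X)$ to $(u',X')$, independently of $W_1$ given $u$. Then $u',u,\ldots,W_1$ is a run of length $j+1$ whose first step has type $i$. The three numbers $H(W_1\mid u')$, one for each $i$, are at least $\phi(j)$, and their average is at most $\phi(j+1)\leq\phi(2j)$. So each is at most $\phi(j)+3H(u)/q$. Since $W_1-u'=W_1-f_i(X)-u+f_i(X')$, we get from \eqref{eq:increment} that
\[
H(W_1-f_i(X)\mid u)\leq H(W_1-u')+I(X;X'\mid u)\leq\phi(j)+\kappa.
\]
Equivalently, $I(W_i-f_i(X);X\mid u)\leq\kappa$.

By \eqref{eq:subadd}, the variable $T=W_1+W_2-W_3-f(X)$ satisfies $I(T;X\mid u)\leq3\kappa$. With \eqref{eq:triple} this gives
\[
H(W_1-f(X)\mid u)=H(T\mid u,W_2,W_3)\leq H(T\mid u)\leq\phi(j)+5\kappa.
\]
Finally, $I(W_1,X;u)\leq H(u)-\phi(j)+\beta$ by \eqref{eq:subadd}, so $H(W_1-f(X))\leq H(u)+5\kappa+\beta$. As $I(W_1;X)\leq I(u;X)\leq\beta$, we can take $W=W_1$.
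\end{proof}

The next lemma turns a translation along a segment into entropy along that segment.

\begin{lem}\label{lem:segment}
Let $W,V\in\Z^n$ be random variables, let $\ell$ be a subspace of dimension at most $1$, and let $r\geq1$, $j\geq0$. Suppose that $V$ lies within distance $r$ of a fixed segment of length at most $r2^j$ in a translate of $\ell$. Put $R(W)=(\lfloor Q_\ell W\rfloor,\lfloor2^{-j}W\rfloor)$. Then
\[
H(W\mid R(W))\geq H(V\mid W)-\big(H(W+V)-H(W)\big)-O(\log2r).
\]
\end{lem}

\begin{proof}
Each of $R(W)$ and $R(W+V)$ determines the other up to $O(r^{2n})$ choices. Hence
\begin{align*}
H(W+V)&=H(R(W+V))+H(W+V\mid R(W+V))\\
&\geq H(R(W))+H(V\mid W)-O(\log2r).
\end{align*}
Now substitute $H(R(W))=H(W)-H(W\mid R(W))$.
\end{proof}

\subsection{A linearity test}

The following combines the self-correction argument of Blum, Luby and Rubinfeld \cite{BLR} with the stability argument of Hyers \cite{Hyers}. For $t\in[0,1]$ let $F(t)$ be a random vector in a fixed bounded subset of a Euclidean space, whose law depends measurably on $t$. Values of $F$ at different points are sampled independently.

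\begin{lem}\label{lem:test}
Suppose that for a uniformly random solution of $t_0+t_3=t_1+t_2$ in $[0,1]$, we have $|F(t_0)+F(t_3)-F(t_1)-F(t_2)|\leq\rho$ with probability at least $1-\beta$. Then there is a vector $\Gamma$ such that, for independent uniform $t,t'\in[0,1]$,
\[
F(t')-F(t)=(t'-t)\Gamma+O(\rho)
\]
with probability $1-O(\sqrt\beta)$. The implicit constants are absolute.
\end{lem}

\begin{proof}
We may assume that $\beta$ is small. For $|r|\leq1/2$ let $\Delta_r=F(t+r)-F(t)$, where $t$ is uniform subject to $t,t+r\in[0,1]$. Call $r$ \emph{good} if $\Delta_r$ is within $\rho$ of some constant with probability at least $1-\sqrt\beta$. The hypothesis compares two independent copies of $\Delta_r$, where $r=t_1-t_0=t_3-t_2$ has density bounded below on $[-1/2,1/2]$. By Markov's inequality, all $r$ outside a set of measure $O(\sqrt\beta)$ are good.

Every $r\in[-1/2,1/2]$ is therefore a sum $r'+r''$ of good numbers with $|r''|=O(\sqrt\beta)$. Inserting a sample of $F(t+r')$, we see that $\Delta_r$ is within $2\rho$ of a constant $g(r)$ with probability $1-O(\sqrt\beta)$. The function $g$ is bounded.

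If $r,r',r+r'\in[-1/2,1/2]$, then $t,t+r,t+r+r'$ all lie in $[0,1]$ for a set of $t$ of measure at least $1/2$. Sampling $F$ at these three points gives
\[
g(r+r')=g(r)+g(r')+O(\rho).
\]
Let $\Gamma=2g(1/2)$ and $g_0(r)=g(r)-r\Gamma$, so that $g_0(1/2)=0$. Then $2g_0(r)=g_0(2r-\frac12)+O(\rho)$ for $r\geq0$, and $2g_0(r)=g_0(2r+\frac12)+O(\rho)$ for $r<0$. Hence $2\sup|g_0|\leq\sup|g_0|+O(\rho)$, so $g_0=O(\rho)$. This proves the claim when $|t-t'|\leq1/2$. For the other pairs, insert a sample at the midpoint.
\end{proof}

\section{Extremal families and grains}\label{sec:extremal}

\subsection{Families and windows}

A \emph{family} is a sequence of triples $(h,\omega,z)$, whose index we suppress, with the following properties. The integers $h$ tend to infinity, $\omega$ is an auxiliary random variable, and $z=(v,x)$ is a random point of $[0,1)^{2n}\cap2^{-h}\Z^{2n}$ such that
\begin{equation}\label{eq:family}
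H([v]_h\mid[z]_b,\omega)\geq n(h-b)-o(h)\qquad\text{for }0\leq b\leq h.
\end{equation}
Scales such as $b$ are integers, and $o(h)$ terms are uniform in them. We pass to subsequences freely. From here to the end of Section \ref{sec:main}, \emph{all entropies and mutual informations are conditioned on $\omega$, and all functions may depend on $\omega$}. We omit $\omega$ from the notation.

Let $t$ be uniform in $[0,1)$ and independent of $(\omega,z)$, and write $y=\pi_tz$. The \emph{exponent} of the family is $\lim H([y]_h\mid t)/h$, which we assume exists. Let $s$ be the infimum of all exponents. By a diagonal argument it is attained, and we call a family with exponent $s$ \emph{extremal}. If Theorem \ref{thm:main} were false, rounding the counterexamples down to $2^{-h}\Z^{2n}$ would give a family with exponent less than $n$. So we must prove that $s\geq n$.

Let $0\leq b<a\leq h$ with $(a-b)/h$ bounded away from zero. The \emph{window} $[b,a]$ of a family is the sequence
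\[
\big(a-b,\ (\omega,[z]_b),\ 2^{b-a}[z]_a-[z]_b\big).
\]
It is again a family, because \eqref{eq:family} implies $H([v]_a\mid[z]_c)\geq n(a-c)-o(h)$ for all $c\leq a$.

\begin{lem}\label{lem:linear-entropy}
In an extremal family, $H([y]_a\mid[z]_b,t)=s(a-b)+o(h)$ for $0\leq b\leq a\leq h$. In particular, every window is extremal.
\end{lem}

\begin{proof}
The lower bound follows from the minimality of $s$ applied to the window, and is trivial when $a-b=o(h)$. Given $t$, the variable $[z]_b$ determines $[y]_b$ up to $O(1)$ choices, so
\[
H([y]_a\mid[z]_b,t)\leq H([y]_a\mid t)-H([y]_b\mid t)+O(1).
\]
Apply this to $[0,b]$, $[b,a]$ and $[a,h]$. The right-hand sides add up to $sh+o(h)$, so all three lower bounds are sharp.
\end{proof}

\subsection{Parameters}

A \emph{parameter} is a random variable $\xi$, possibly on an extension of the probability space, with $I(z;\xi)=o(h)$. For example, $t$ is a parameter. We use the following two facts without further comment.

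\begin{enumerate}
\item If $\xi'$ is a parameter that determines $\xi$, and $W$ is a function of $(\xi,z)$, then $H(W\mid\xi')=H(W\mid\xi)-o(h)$. Indeed, the difference is at most $I(z;\xi'\mid\xi)\leq I(z;\xi')$. So conditional entropies and mutual informations of such variables also change by $o(h)$.
\item Given $\xi$, a function of $(\xi,z)$ takes at most $2^{2nh}$ values. So if $W,W'$ are two such functions and, outside an event of probability $o(1)$, the pair $(\xi,W)$ determines $W'$ up to $2^{o(h)}$ choices, then $H(W'\mid W,\xi)=o(h)$.
\end{enumerate}

For a random number, vector or matrix $U$, we write $U\lesssim2^{-a}$ if $\|U\|\leq2^{-a+o(h)}$ with probability $1-o(1)$. Equivalently, $\PP(\|U\|>2^{-a+\varepsilon h})\to0$ for every $\varepsilon>0$.

\subsection{Grain structures}

\begin{defn}
A \emph{grain structure} on an extremal family is a pair of random subspaces $S\leq\R^n$ and $L\leq\R^{2n}$ such that $\xi=(t,S,L)$ is a parameter, $\pi_tL\subseteq S$, and, with $Y=Q_Sy$ and $\bar k=\E\dim S$,
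\begin{description}
\item[(G1)] $H([y]_h\mid[Y]_h,\xi)\geq\bar kh-o(h)$;
\item[(G2)] $H([Q_Lz]_h\mid[Y]_h,\xi)=o(h)$.
\end{description}
Its \emph{value} is $\lim\E\big((2n+1)\dim S-\dim L\big)$, which we assume exists.
\end{defn}

If $L=\pi_t^{-1}S$, then $Q_Lz$ and $Y$ are related by a similarity of ratio $\sqrt{1+t^2}$, and (G2) is automatic. In particular $S=0$, $L=\ker\pi_t$ is a grain structure.

\begin{lem}\label{lem:grain}
Let $(S,L)$ be a grain structure and let $\xi$ be a parameter that determines $(t,S,L)$. For $0\leq b\leq a\leq h$ the following hold.
\begin{enumerate}
\item $H([Y]_a\mid\xi)=(s-\bar k)a+o(h)$.
\item $I([Y]_a;[z]_b\mid[Y]_b,\xi)=o(h)$.
\item $H([Q_Lz]_a\mid[Y]_a,\xi)=o(h)$.
\item If $\xi$ determines a vector $e\in S$, then $H([y]_a\mid[Q_ey]_a,\xi)\geq\PP(e\neq0)\,a-o(h)$.
\item $(S,L)$ is a grain structure on every window.
\end{enumerate}
\end{lem}

\begin{proof}
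Condition on $\xi$ throughout. Given $[Y]_h$, the point $y$ lies within $O(2^{-h})$ of a translate of $S$. So $H([y]_h\mid[y]_a,[Y]_h)\leq\bar k(h-a)+O(1)$, and (G1) gives $H([y]_a\mid[Y]_a)\geq\bar ka-o(h)$. The reverse inequality is trivial, and (1) follows from Lemma \ref{lem:linear-entropy}. We also get (4), because $H([Q_ey]_a\mid[Y]_a)\leq(\bar k-\PP(e\neq0))a+O(1)$.

Similarly $H([y]_a\mid[Y]_a,[z]_b)\leq\bar k(a-b)+O(1)$. By Lemma \ref{lem:linear-entropy} and (1), this implies
\[
H([Y]_a\mid[z]_b)\geq(s-\bar k)(a-b)-o(h)=H([Y]_a\mid[Y]_b)-o(h).
\]
Since $[z]_b$ determines $[Y]_b$ up to $O(1)$ choices, we obtain (2), and both of the last two inequalities are equalities up to $o(h)$. The first of these equalities is (G1) for the window $[b,a]$.

By (2) and (G2),
\[
H([Q_Lz]_a\mid[Y]_a)\leq H([Q_Lz]_a\mid[Y]_h)+I([Y]_h;[z]_a\mid[Y]_a)+O(1)=o(h).
\]
This is (3), and it gives (G2) for the window. Lastly, a parameter remains a parameter on every window, by the chain rule. This proves (5).
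\end{proof}

\subsection{Maximal grain structures}

By another diagonal argument, the supremum of the values of all grain structures on all extremal families is attained. \emph{Fix a family and a grain structure $(S,L)$ attaining it.} The next two lemmas say that $S$ cannot be enlarged and $L$ cannot be reduced. In both, $\xi$ is a parameter that determines $(t,S,L)$.

\begin{lem}\label{lem:maxS}
Let $0\leq c\leq a\leq h$, and let $\zeta$ be a random variable with $I(z;\zeta\mid[Y]_c,\xi)=o(h)$. Suppose that $(\xi,\zeta)$ determines an integer $b\in[c,a]$ and a subspace $\ell\leq S^\perp$, which is a line if $b<a$ and zero if $b=a$. If
\begin{equation}\label{eq:saturated}
H([Y]_a\mid[Q_\ell Y]_a,[Y]_b,\xi,\zeta)\geq\E(a-b)-o(h),
\end{equation}
then $\E(a-b)=o(h)$.
\end{lem}

\begin{proof}
If not, then along a subsequence there is $\varepsilon>0$ such that the event $\cE=\{b\leq b_0\}$, where $b_0=a-\lceil\varepsilon h\rceil$, has probability at least $\varepsilon$. On $\cE$ put $S'=S+\ell$ and $L'=\pi_t^{-1}S'$, and elsewhere put $(S',L')=(S,L)$. Let $Y'=Q_{S'}y$. We show that $(S',L')$ is a grain structure on the window $[b_0,a]$. Its value exceeds the maximum by at least $\varepsilon$, so this is a contradiction.

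As $b_0\geq c$, we have $I(z;\xi,\zeta\mid[z]_{b_0})\leq I(z;\xi)+I(z;\zeta\mid[Y]_c,\xi)+O(1)=o(h)$. So $(\xi,\zeta)$ is a parameter on the window, and we may check (G1) and (G2) conditionally on it. Property (G2) is automatic on $\cE$, and is inherited off $\cE$.

For each value of $(\xi,\zeta)$, the entropy in \eqref{eq:saturated} is at most $a-b+O(1)$. So the part of it coming from $\cE$ is at least $\E((a-b)1_\cE)-o(h)$. On $\cE$, further conditioning on $[Y]_{b_0}$ costs at most $b_0-b+O(1)$. Hence
\[
H([Y]_a\mid[Y']_a,[Y]_{b_0},\xi,\zeta)\geq\PP(\cE)(a-b_0)-o(h).
\]
Conditioning also on $[z]_{b_0}$ costs at most
\begin{align*}
&I([Y]_a,\zeta;[z]_{b_0}\mid[Y]_{b_0},\xi)+O(1)\\
&\qquad\leq I([Y]_a;[z]_{b_0}\mid[Y]_{b_0},\xi)+I(z;\zeta\mid[Y]_a,\xi)+O(1),
\end{align*}
which is $o(h)$ by Lemma \ref{lem:grain}(2) and the hypothesis on $\zeta$. Adding the resulting bound to (G1) for $S$ on the window gives (G1) for $S'$.
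\end{proof}

\begin{lem}\label{lem:minL}
Let $a\leq h$, and suppose that $\xi$ determines a linear map $\chi\lesssim1$ from $\R^{2n}$ to $\R^n$ or $\R^{2n}$. If $H([\chi z]_a\mid[Y]_a,\xi)=o(h)$, then $\chi P_L\lesssim2^{-a}$.
\end{lem}

\begin{proof}
If not, then along a subsequence there is $\varepsilon\in(0,1)$ such that $\lambda=\|\chi P_L\|$ exceeds $2^{-a+\varepsilon h}$ with probability at least $\varepsilon$. On this event choose unit vectors $w$ and $e\in L$ with $P_L\chi^*w=\lambda e$, so that
\[
\lambda\langle e,z\rangle=\langle w,\chi z\rangle-\langle w,\chi Q_Lz\rangle.
\]
Elsewhere put $e=0$. Let $c=\lfloor\varepsilon h/2\rfloor$. By the hypothesis and Lemma \ref{lem:grain}(3), we have $H([\langle e,z\rangle]_c\mid[Y]_h,\xi)=o(h)$. By Lemma \ref{lem:grain}(2), we can replace $[Y]_h$ here by $[Y]_c$. So $(S,L\cap e^\perp)$ is a grain structure on the window $[0,c]$, and its value exceeds the maximum.
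\end{proof}

\section{Renormalization in the space of lines}\label{sec:renorm}

Throughout this section $m=\lfloor\alpha h\rfloor$ for a fixed $0<\alpha\leq1/2$.

\subsection{Nearby heights}

Independently of $(\omega,z)$, choose a uniformly random level-$m$ dyadic interval $J\subseteq[0,1)$ and independent uniform points $t_0,t_1,t_2\in J$. Let $t_3\in J$ be congruent to $t_1+t_2-t_0$ modulo $2^{-m}$. Given $(\omega,z,t_0,\ldots,t_3)$, draw pairs $(S_i,L_i)$ independently, from the conditional law of $(S,L)$ given $(\omega,z)$ and $t=t_i$.

Each $(\omega,z,t_i,S_i,L_i)$ has the same law as $(\omega,z,t,S,L)$, so Section \ref{sec:extremal} applies to each index $i$. By \eqref{eq:subadd}, the whole collection $\xi=(t_i,S_i,L_i)_{i=0}^3$ is a parameter. Write
\[
P_i=P_{S_i},\quad Q_i=Q_{S_i},\quad y_i=\pi_{t_i}z,\quad Y_i=Q_iy_i,\quad\tau_i=t_i-t_0.
\]

\begin{prop}\label{prop:lip}
$P_i-P_0\lesssim2^{-m}$ for $i=1,2,3$.
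\end{prop}

\begin{proof}
Let $b=\min\{m,\lceil-\log\|Q_0P_i\|\rceil\}$. If $b<m$, let $e\in S_i$ be a unit vector with $|Q_0e|=\|Q_0P_i\|$. Otherwise let $e=0$. Put $\ell=\R Q_0e$.

Given $\xi$ and $[Q_ey_i]_m$, the points $y_i$ and $y_0=y_i+O(2^{-m})$ lie within $O(2^{-m})$ of a bounded segment in the direction $e$. So $([Q_\ell Y_0]_m,[Y_0]_b)$ takes $O(1)$ values. If $[Y_0]_m$ is also given, then $[y_i]_m$ takes $O(2^b)$ values when $b<m$, and one value when $b=m$. By Lemma \ref{lem:grain}(4),
\begin{align*}
H([Y_0]_m\mid[Q_\ell Y_0]_m,[Y_0]_b,\xi)&\geq H([y_i]_m\mid[Q_ey_i]_m,\xi)-\E(b1_{b<m})-O(1)\\
&\geq\E(m-b)-o(h).
\end{align*}
Lemma \ref{lem:maxS}, with $c=0$ and $\zeta$ trivial, gives $Q_0P_i\lesssim2^{-m}$. In the same way $Q_iP_0\lesssim2^{-m}$. Finally, $P_i-P_0=Q_0P_i-P_0Q_i$.
\end{proof}

\subsection{The renormalization}

Define
\[
B_i=Q_0P_iP_0,\qquad A_i=\tau_iQ_0p-B_i\pi_{t_0}.
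\]
By Proposition \ref{prop:lip}, we have $A_i,B_i\lesssim2^{-m}$, while $Q_0P_iQ_0$ and $P_0Q_iP_0$ are $\lesssim2^{-2m}$. Expanding with $\mathrm{Id}=P_0+Q_0$ and $\pi_{t_i}=\pi_{t_0}+\tau_ip$, we find
\begin{align}
P_i-P_0-(B_i+B_i^*)&\lesssim2^{-2m},\label{eq:P}\\
Q_0Q_i\pi_{t_i}-(Q_0\pi_{t_0}+A_i)&\lesssim2^{-2m}.\label{eq:A}
\end{align}

We now condition on $\cC=(\xi,[Y_0]_m)$, which confines $z$ to a slab of width $O(2^{-m})$. We stretch the slab to unit width, leave its long directions unchanged, and view the result at resolution $2^{-m}$. In terms of random variables, this means working with
\[
u=[Y_0]_{2m},\qquad X=[z]_m,\qquad f_i(X)=\lfloor2^mA_iX\rfloor.
\]
By \eqref{eq:A}, passing from $t_0$ to $t_i$ becomes the translation of $u$ by $f_i(X)$. Note that $f_0=0$.

\begin{lem}\label{lem:renorm}
$I(u+f_i(X);X\mid\cC)=o(h)$ for $i=0,1,2,3$.
\end{lem}

\begin{proof}
By \eqref{eq:A}, $u+f_i(X)-[Q_0Y_i]_{2m}\lesssim1$. With probability $1-o(1)$, the map $Q_0$ is $2$-bi-Lipschitz on $S_i^\perp$. Also $Y_i-Y_0\lesssim2^{-m}$. So at a cost of $o(h)$ we may replace $u+f_i(X)$ by $[Y_i]_{2m}$, and $[Y_0]_m$ by $[Y_i]_m$. What remains is $I([Y_i]_{2m};[z]_m\mid[Y_i]_m,\xi)$, which is $o(h)$ by Lemma \ref{lem:grain}(2).
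\end{proof}

\subsection{The grains are differentiable}

\begin{prop}\label{prop:diff}
Let $\chi=A_1/\tau_1$. Then $\chi\lesssim1$ and $A_2-\tau_2\chi\lesssim2^{-2m}$.
\end{prop}

\begin{proof}
Let $\cE$ be the event $t_0+t_3=t_1+t_2$, which has probability $2/3$. Put $B=B_1+B_2-B_3$. We first show that $B1_\cE\lesssim2^{-2m}$.

Remove from $\cE$ an event of probability $o(1)$, determined by $\xi$, so that $\|B\|\leq2^{-m+o(h)}$ on what remains. There let $b$ be the integer of $[m,2m]$ nearest to $\lceil-\log\|B\|\rceil$, and elsewhere let $b=2m$. If $b<2m$, choose a unit vector $e$ with $|Be|=\|B\|$. Otherwise let $e=0$. Put $\ell=\R Be$. Then $e\in S_0$ and $\ell\leq S_0^\perp$.

Fix a value of $\cC$ with $b<2m$. Since $\tau_1+\tau_2=\tau_3$, the function $f=f_1+f_2-f_3$ satisfies
\[
V:=-f(X)=2^{2m}B\bar y+O(1),\qquad\text{where }\bar y=2^{-m}\pi_{t_0}X=y_0+O(2^{-m}).
\]
Let $\theta=[Q_e\bar y]_m$. Given $\theta$, the vector $V$ lies within $2^{o(h)}$ of a segment parallel to $\ell$ of length at most $2^{2m-b+o(h)}$. Let $\beta$ be the sum of the four mutual informations of Lemma \ref{lem:renorm} at this value of $\cC$, and take $W$ from Lemma \ref{lem:sums}. We apply Lemma \ref{lem:segment} conditionally on $\theta$, with $j=2m-b$. Since $W$ has the law of $u$ and $I(W;X)\leq\beta$, we get
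\begin{equation}\label{eq:local}
H(u\mid R(u))\geq H(W\mid R(W),\theta)\geq H(V\mid\theta)-O(h/q+2^q\beta)-o(h).
\end{equation}

The vector $BQ_e\bar y$ is orthogonal to $Be$, and $|Be|\geq2^{-b}$. So $V$ determines $\langle\bar y,e\rangle$ to within $O(2^{b-2m})$, and $(V,\theta)$ determines $[y_0]_m$ up to $O(2^{b-m})$ choices. Moreover, given $\xi$, each of $(\theta,[Y_0]_m)$ and $[Q_ey_0]_m$ determines the other up to $O(1)$ choices. Therefore the integral of $H(V\mid\theta)$ over the values of $\cC$ with $b<2m$ is at least
\[
H([y_0]_m\mid[Q_ey_0]_m,\xi)-\E((b-m)1_{b<2m})-O(1)\geq\E(2m-b)-o(h),
\]
by Lemma \ref{lem:grain}(4). Now integrate \eqref{eq:local}. Since $\E\beta=o(h)$, we can let $q\to\infty$ so slowly that the errors are $o(h)$. We obtain
\[
H([Y_0]_{2m}\mid[Q_\ell Y_0]_{2m},[Y_0]_b,\xi)\geq\E(2m-b)-o(h).
\]
Lemma \ref{lem:maxS} gives $\E(2m-b)=o(h)$, so $B1_\cE\lesssim2^{-2m}$.

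By \eqref{eq:P}, there is thus $\rho=2^{-2m+o(h)}$ such that, conditionally on $\cE$,
\[
\|P_0+P_3-P_1-P_2\|\leq\rho
\]
with probability $1-o(1)$. By Markov's inequality, this still holds after conditioning on $(\omega,z,J)$, outside a set of values of probability $o(1)$. For the remaining values, rescale $J$ to the unit interval and apply Lemma \ref{lem:test} to the random matrix $P_S$. This gives a matrix $\Gamma=\Gamma(\omega,z,J)$ with
\[
P_i-P_0-\tau_i\Gamma\lesssim2^{-2m}\qquad\text{for }i=1,2.
\]
Since $B_i=Q_0(P_i-P_0)P_0$, we deduce that $\tau_1B_2-\tau_2B_1\lesssim2^{-3m}$, and hence $\tau_1A_2-\tau_2A_1\lesssim2^{-3m}$. Both claims follow, because $2^{-m}/\tau_1\lesssim1$.
\end{proof}

\subsection{The derivative of $L$ vanishes}

\begin{prop}\label{prop:chi}
$\chi P_{L_0}\lesssim2^{-m}$.
\end{prop}

\begin{proof}
Let $\xi'=(t_i,S_i,L_i)_{i=0,1}$, which determines $\chi$, and let $\cC'=(\xi',[Y_0]_m)$. Replacing $\chi$ by $0$ on an event of probability $o(1)$, we may assume that $\|\chi\|\leq2^{o(h)}$ always. Given $\cC'$, the variable $\tau=\tau_2$ is uniform on an interval of length $2^{-m}$ and independent of $(u,X)$. Put $g_\tau(X)=\lfloor2^m\tau\chi X\rfloor$. By Proposition \ref{prop:diff}, $g_\tau(X)-f_2(X)\lesssim1$. So by Lemma \ref{lem:renorm}, the quantity
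\[
\beta=I(u;X)+I(u+g_\tau(X);X\mid\tau),
\]
computed at a given value of $\cC'$, has mean $o(h)$.

Fix a value of $\cC'$. Let $(u',X')$ be a conditionally independent copy of $(u,X)$ given $(\tau,u+g_\tau(X))$, and put $\zeta=(X,X')$. Then $u'$ has the law of $u$, and $I(X';u,X,\tau)\leq\beta$. Consequently
\begin{equation}\label{eq:three}
I(X;X')\leq\beta,\qquad I(u;\zeta)\leq2\beta,\qquad I(\tau;u,\zeta)\leq\beta.
\end{equation}

Let $\Delta=2^{-m}\chi(X-X')$, and let $b$ be the integer of $[m,2m]$ nearest to $m+\lceil-\log|\Delta|\rceil$. Put $\ell=\R\Delta$ if $b<2m$, and $\ell=0$ otherwise. We have
\[
V:=u'-u=2^{2m}\tau\Delta+O(1).
\]
Given $\zeta$, this vector lies within $O(1)$ of a segment parallel to $\ell$ of length at most $2^{2m-b+o(h)}$. Each of its values confines $\tau$ to an $O(2^{b-2m})$ fraction of its range. By \eqref{eq:three}, the law of $\tau$ given $(u,\zeta)$ has mean relative entropy at most $\beta$ with respect to the uniform law. Therefore
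\[
H(V\mid u,\zeta)\geq\E(2m-b)-\beta-O(1).
\]
Also $H(u+V\mid\zeta)\leq H(u)\leq H(u\mid\zeta)+2\beta$. Apply Lemma \ref{lem:segment} conditionally on $\zeta$, and average over $\cC'$. This gives
\[
H([Y_0]_{2m}\mid[Q_\ell Y_0]_{2m},[Y_0]_b,\xi',\zeta)\geq\E(2m-b)-o(h).
\]

Both sides depend only on the joint law of $(\omega,\cC',u,\zeta)$. So the inequality persists if we redraw $\zeta$ from its conditional law given $(\omega,\cC',u)$, independently of $z$. For the redrawn variable, $I(z;\zeta\mid\cC')=I(u;\zeta\mid\cC')=o(h)$. Lemma \ref{lem:maxS}, with $c=m$ and $a=2m$, shows that $\E(2m-b)=o(h)$.

Returning to the original $\zeta$, we have proved that $\Delta\lesssim2^{-m}$. Thus, outside an event of probability $o(1)$, the pair $(\xi',X')$ determines $\lfloor\chi X\rfloor$ up to $2^{o(h)}$ choices. By the first inequality in \eqref{eq:three}, $H(\lfloor\chi X\rfloor\mid\cC')=o(h)$. Since $[\chi z]_m-\lfloor\chi X\rfloor\lesssim1$, we get $H([\chi z]_m\mid[Y_0]_m,\xi')=o(h)$. Lemma \ref{lem:minL} completes the proof.
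\end{proof}

\begin{prop}\label{prop:flat}
$P_{L_1}-P_{L_0}\lesssim2^{-2m}$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:chi}, $A_1P_{L_0}\lesssim2^{-2m}$. Also $Q_0\pi_{t_0}P_{L_0}=0$, since $\pi_{t_0}L_0\subseteq S_0$. As $Q_0$ is $2$-bi-Lipschitz on $S_1^\perp$ with probability $1-o(1)$, it follows from \eqref{eq:A} that $Q_1\pi_{t_1}P_{L_0}\lesssim2^{-2m}$. Hence
\[
H([Y_1]_{2m}\mid[Q_{L_0}z]_{2m},\xi)=o(h).
\]
Combining this with Lemma \ref{lem:grain}(3) for the indices $0$ and $1$, we get
\[
H([Q_{L_1}z]_{2m}\mid[Y_0]_{2m},\xi)=o(h).
\]
Lemma \ref{lem:minL} gives $Q_{L_1}P_{L_0}\lesssim2^{-2m}$. The pair $(L_0,L_1)$ is exchangeable, so also $Q_{L_0}P_{L_1}\lesssim2^{-2m}$, and the claim follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We must show that $s\geq n$. Let $k=\dim S$, and consider the random matrix-valued polynomial
\[
\Phi(r)=\textstyle\bigwedge^{k+1}(\pi_rP_L),\qquad r\in\R.
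\]
Its degree is at most $k+1$, and the coefficient of $r^{k+1}$ is $\bigwedge^{k+1}(pP_L)$. All its coefficients are bounded Lipschitz functions of $P_L$.

\begin{lem}
$\Phi^{(j)}(t)\lesssim2^{-h/2^j}$ for $0\leq j\leq n+1$.
\end{lem}

\begin{proof}
We have $\Phi(t)=0$, because $\pi_tL\subseteq S$. Assume the claim for $j$, and apply Section \ref{sec:renorm} with $m=\lfloor h/2^{j+1}\rfloor$. Let $\Phi_i$ be the polynomial attached to $(S_i,L_i)$. Then $\Phi_i^{(j)}(t_i)\lesssim2^{-2m}$ for $i=0,1$.

By Proposition \ref{prop:lip}, $\dim S_0=\dim S_1$ with probability $1-o(1)$. By Proposition \ref{prop:flat}, the coefficients of $\Phi_1-\Phi_0$ are then $\lesssim2^{-2m}$. So $\Phi_0^{(j)}(t_1)\lesssim2^{-2m}$, and Taylor's formula gives $\tau_1\Phi_0^{(j+1)}(t_0)\lesssim2^{-2m}$. Since $2^{-m}/\tau_1\lesssim1$, this is the claim for $j+1$.
\end{proof}

Taking $j=k+1$, we find that $\bigwedge^{k+1}(pP_L)\lesssim2^{-h/2^{n+1}}$. Let
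\[
a=\Big\lfloor\frac{h}{(n+1)2^{n+1}}\Big\rfloor.
\]
All singular values of $pP_L$ after the first $k$ are then $\lesssim2^{-a}$. Thus, with probability $1-o(1)$, the vector $pP_Lz$ lies within $2^{-a+o(h)}$ of a $k$-dimensional subspace determined by $\xi=(t,S,L)$. Now $v=pQ_Lz+pP_Lz$. By \eqref{eq:family} and parts (3) and (1) of Lemma \ref{lem:grain},
\begin{align*}
na-o(h)\leq H([v]_a\mid\xi)&\leq H([Q_Lz]_a\mid\xi)+\bar ka+o(h)\\
&\leq H([Y]_a\mid\xi)+\bar ka+o(h)=sa+o(h).
\end{align*}
Hence $s\geq n$, which proves Theorem \ref{thm:main}.

\section{Proof of Theorems \ref{thm:mink} and \ref{thm:haus}}\label{sec:rest}

\subsection{Proof of Theorem \ref{thm:mink}}

Fix $\varepsilon>0$ and take $\eta$ from Theorem \ref{thm:main}. Among the lines witnessing that $K$ is sticky, keep those that are graphs over the $t$-axis. They form a countable union of bounded subsets of $\R^{2n}$, each of upper Minkowski dimension less than $n+\eta/2$. After splitting these sets further, each has a rational interval of heights over which all its lines lie in $K$. Both properties pass to closures, and one of the closures has a direction set of positive Lebesgue measure. After an affine change of coordinates in $\R^{n+1}$, we therefore have a compact set $E\subseteq[0,1)^{2n}$, of upper Minkowski dimension less than $n+\eta/2$, such that $pE$ has positive measure and $(t,\pi_tz)\in K$ for all $z\in E$ and $t\in[0,1]$.

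Let $v$ be uniform on $pE$, and let $z\in E$ be a Borel function of $v$ with $pz=v$. Then
\[
H([v]_h)\geq nh-O_E(1),\qquad H([z]_b)\leq(n+\eta/2)b+O_E(1).
\]
So \eqref{eq:hyp} holds for all large $h$. For $t$ uniform and independent of $z$, Theorem \ref{thm:main} gives
\[
H([(t,\pi_tz)]_h)\geq h+H([\pi_tz]_h\mid t)\geq(n+1-\varepsilon)h.
\]
Thus $K$ meets at least $2^{(n+1-\varepsilon)h}$ level-$h$ cubes for all large $h$, and its lower Minkowski dimension is at least $n+1-\varepsilon$.

If the packing dimension of $K$ is less than $d$, then $(t,\pi_tz)$ lies in a set of upper Minkowski dimension less than $d$ with probability arbitrarily close to $1$. Its entropy at level $h$ is then at most $dh+o(h)$, so $d\geq n+1-\varepsilon$. Letting $\varepsilon\to0$ proves the theorem.

\subsection{Proof of Theorem \ref{thm:haus}}\label{sec:haus}

We first localize Theorem \ref{thm:main} in $t$.

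\begin{lem}\label{lem:interval}
After decreasing $\eta$, the conclusion of Theorem \ref{thm:main} holds for the average over any dyadic interval in $[0,1]$ of level $l\leq\eta h$.
\end{lem}

\begin{proof}
Let $t_0$ be the left endpoint, and put $\tilde z=(v,\,2^l\pi_{t_0}z\bmod1)$. Then $[z]_b$ determines $[\tilde z]_b$ up to $2^{O(l+1)}$ choices, so $\tilde z$ satisfies \eqref{eq:hyp} with $O(\eta)$ in place of $\eta$. For $t=t_0+2^{-l}r$ with $r\in[0,1]$, the variable $[\pi_tz]_h$ determines $[\pi_r\tilde z]_h$ up to $2^{O(l+1)}$ choices. Now apply Theorem \ref{thm:main} to $\tilde z$, with $\varepsilon/2$.
\end{proof}

Normalize $E$ and choose $z$ and $t$ as above, and write $y=\pi_tz$. Constants may now depend on $E$ and $\varepsilon$. The covering hypothesis gives
\begin{equation}\label{eq:rate}
H([v]_a\mid[z]_b)\geq n(a-b)-O(1+b^\gamma)\qquad\text{for }b\leq a.
\end{equation}

Suppose that the union of the segments has Hausdorff dimension less than $n+1-5\varepsilon$. Cover it by small dyadic cubes whose side lengths, raised to the power $n+1-5\varepsilon$, sum to at most $1$. Group together the cubes with levels in $(2^{j-1},2^j]$. For arbitrarily large $N=2^j$, we obtain a union of level-$N$ cubes of volume at most $2^{-2\varepsilon N}$ which contains $(t,y)$ with probability at least $j^{-2}$. Discard the heights at which its slice has volume greater than $2^{-\varepsilon N}$. This leaves an event $G$ with
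\begin{equation}\label{eq:G}
\PP(G)\geq\tfrac12(\log N)^{-2},\qquad H'([y]_N\mid t)\leq(n-\varepsilon)N,
\end{equation}
where a prime denotes conditioning on $G$.

Take $\eta$ from Lemma \ref{lem:interval} for $\varepsilon/4$, with $1/\eta\geq2$ an integer. Fix $\gamma<\gamma_1<\gamma_2<1$, and let $h_1<\cdots<h_M$ be the powers of $1/\eta$ in $[N^{\gamma_1},N^{\gamma_2}]$. Then $M$ is comparable to $\log N$.

Let $h$ be one of these numbers. For a dyadic cube $D$ of positive probability, let $z^D$ be $z$ conditioned on $D$ and rescaled to $[0,1)^{2n}$. Call $D$ \emph{good} if $z^D$ satisfies \eqref{eq:hyp}. Put
\[
d_h(D,t)=n-H([\pi_tz^D]_h)/h
\]
if $D$ is good, and $d_h(D,t)=0$ otherwise. Let $d_h(z,t)$ be the average of $d_h(D,t)$ over the cubes $D\ni z$ of levels $b=0,h,2h,\ldots$ with $b+h\leq N$. We estimate $\E'd_h$ in two ways.

\emph{Upper bound.} Fix $z$. Up to an error $o(1)$, the bounded function $d_{h_i}(z,\cdot)$ depends only on $[t]_{h_i}$. By Lemma \ref{lem:interval}, its conditional mean given $[t]_{\eta h_i}$ is at most $\varepsilon/4$, and $\eta h_i=h_{i-1}$ for $i>1$. By the Azuma--Hoeffding inequality, $\frac1M\sum_id_{h_i}$ exceeds $\varepsilon/2$ with probability at most $N^{-c}$, for some $c>0$. This is $o(\PP(G))$, so
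\begin{equation}\label{eq:upper}
\frac1M\sum_{i=1}^M\E'd_{h_i}\leq\frac\varepsilon2+o(1).
\end{equation}

\emph{Lower bound.} Fix $h=h_i$. By \eqref{eq:G} and the chain rule, as in Lemma \ref{lem:linear-entropy},
\begin{equation}\label{eq:blocks}
\sum_bH'([y]_{b+h}\mid[z]_b,t)\leq(n-\varepsilon)N+O(N/h),
\end{equation}
where $b$ runs over the levels above. Compare the conditional laws of $[z]_{b+h}$ given $([z]_b,t)$ under $\PP'$ and under $\PP$. By the chain rule, the $\PP'$-means of their relative entropies sum to at most $\log(1/\PP(G))=o(N/h)$. By Pinsker's inequality, their total variation distance is $o(1)$ on average. So at a cost of $o(N)$ we may replace each term of \eqref{eq:blocks} by the $\PP'$-mean of $H([\pi_tz^D]_h)$, where $D$ is the level-$b$ cube containing $z$.

It remains to discard the cubes that are not good. The quantity $n(h-b')-H([pz^D]_h\mid[z^D]_{b'})$ is non-negative, has $\PP$-mean $O(N^\gamma)$ by \eqref{eq:rate}, and changes by $O(1)$ when $b'$ increases by one. Markov's inequality at $O(1/\eta)$ values of $b'$ shows that $D$ fails to be good with probability $O(N^\gamma/h)=o(\PP(G))$. Hence \eqref{eq:blocks} gives $\E'd_{h_i}\geq\varepsilon-o(1)$, uniformly in $i$. This contradicts \eqref{eq:upper}, and proves Theorem \ref{thm:haus}.

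\end{document}
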